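\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\id}{{\rm id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\begin{document}

\title[The $\sqrt n$ width--volume inequality]{A proof of the $\sqrt n$ width--volume inequality in Euclidean space}
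\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact set $X\subset\R^N$ can be mapped into an $(n-1)$-dimensional polyhedron so that no point moves much farther than $\sqrt n\,\HH^n(X)^{1/n}$. More precisely, we determine the best constant in the Euclidean width--volume inequality up to a factor smaller than $2$, in every dimension and codimension. We also obtain a version, again of optimal order in $n$, which only involves the volumes of balls of one radius.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A set of small $n$-dimensional volume is close to a set of dimension $n-1$. This principle goes back to the deformation theorem of Federer and Fleming \cite{FF}, and since the work of Gromov \cite{Gr1,Gr2} it has been one of the main tools in the study of isoperimetric and systolic inequalities. Guth \cite{Guth} proved it for arbitrary Riemannian manifolds, under a hypothesis on the volumes of balls of a single radius. Liokumovich, Lishak, Nabutovsky and Rotman \cite{LLNR} extended his theorem to metric spaces, and Papasoglu \cite{Pa} then found a short proof. More recently, attention has turned to the dependence of the constants on $n$; see Nabutovsky \cite{Na} and Avvakumov and Nabutovsky \cite{AN}.

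In this paper we find the correct dependence for subsets of Euclidean space. Let us first fix the terminology. For integers $1\le n\le N$ and a compact set $X\subset \R^N$, the (Alexandrov) $(n-1)$-width of $X$ is
$$W_{n-1}(X)=\inf_F\ \sup_{x\in X}|F(x)-x|,$$
where $F$ runs over the continuous maps from $X$ into finite polyhedra of dimension at most $n-1$ in $\R^N$. The fibers of such a map have diameter at most $2\sup|F(x)-x|$, so the Urysohn $(n-1)$-width of $X$ is at most $2W_{n-1}(X)$. We write $\HH^n$ for the $n$-dimensional Hausdorff measure and $\omega_n$ for the volume of the unit ball of $\R^n$.

A flat $n$-dimensional disc of radius $r$ has width $r$ and volume $\omega_nr^n$. Since $\omega_n^{-1/n}\sim\sqrt{n/(2\pi e)}$, the constant in an inequality between width and $\HH^n(X)^{1/n}$ must grow at least like $\sqrt n$. It is expected that this is the true order, both here and in the systolic inequality (see the discussions in \cite{Na,AN}). In Euclidean space the problem reads as follows.

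\begin{conjecture}\label{conj}
There is an absolute constant $C$ such that
$$W_{n-1}(X)\le C\sqrt n\,\HH^n(X)^{1/n}$$
for all $1\le n\le N$ and all compact sets $X\subset\R^N$.
\end{conjecture}

The Federer--Fleming argument gives a constant which depends on $N$. For submanifolds, Nabutovsky's theorem \cite{Na} gives the constant $Cn$ in every codimension. Avvakumov and Nabutovsky \cite{AN} obtained $C\sqrt n$ for closed submanifolds when the displacement $F(x)-x$ is measured in the $\ell^\infty$ norm, which can be smaller than the Euclidean norm by a factor $\sqrt N$. For hypersurfaces they obtained the constant $\sqrt3$ in the $\ell^\infty$ norm, and this implies Conjecture \ref{conj} in that case.

We prove the conjecture in full. Let $G_n$ be an $n\times n$ matrix with independent standard Gaussian entries, and put
\begin{equation}\label{e:gamma}
\gamma_n=\frac{\sqrt n}{\E\,|\det G_n|^{1/n}}.
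\end{equation}
We will see in Section \ref{s:gauss} that $\gamma_n<2$ for all $n$, and that $\limsup_{n\to\infty}\gamma_n\le\sqrt e$.

\begin{theorem}\label{t:main}
Let $X\subset\R^N$ be a compact set with $\HH^n(X)<\infty$. Then
\begin{equation}\label{e:main}
W_{n-1}(X)\le \gamma_n\Big(\frac{\HH^n(X)}{\omega_n}\Big)^{1/n}\le\sqrt n\,\HH^n(X)^{1/n}.
\end{equation}
If $X$ is $n$-rectifiable, then there is also a $1$-Lipschitz map $\vphi:\R^N\to\R^N$ which satisfies $\HH^n(\vphi(X))=0$ and moves no point farther than $\gamma_n(\HH^n(X)/\omega_n)^{1/n}$.
\end{theorem}

Because of the flat disc, $\gamma_n$ cannot be replaced by any number smaller than $1$. Our second result replaces the total volume by the volumes of balls, as in Guth's theorem.

\begin{theorem}\label{t:local}
Let $X\subset\R^N$ be compact and let $r>0$. Suppose that
$$\HH^n\big(X\cap B(x,10^5r)\big)\le\omega_nr^n\quad\text{ for all }x\in\R^N.$$
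Then $W_{n-1}(X)\le 20\,r$.
\end{theorem}

Thus the width is less than $R$ as soon as every ball of radius $R$ carries volume at most $c^n\omega_nR^n$, where $c=10^{-5}$. This is false for $c=1$, as large flat discs show. The threshold provided by \cite{Na} has the form $(cR/n)^n$, which is smaller by a factor of about $n^{n/2}$.

Recall that a closed connected $n$-manifold $M$ is essential if its classifying map $M\to K(\pi_1(M),1)$ is not homotopic to a map into the $(n-1)$-skeleton. The two theorems have the following systolic consequence.

\begin{coro}\label{c:sys}
Let $M\subset\R^N$ be an essential submanifold of dimension $n$.
\begin{enumerate}
\item Some ball of radius $\sqrt n\,\HH^n(M)^{1/n}$ contains a loop of $M$ which is not contractible in $M$.
\item If no ball of radius $R$ contains such a loop, then $\HH^n(M\cap B)>10^{-5n}\omega_nR^n$ for some ball $B$ of radius $R$.
\end{enumerate}
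\end{coro}

In \cite{AN} the first conclusion is proved with a cube of side $C\sqrt n\,\HH^n(M)^{1/n}$ in $\R^N$ in place of the ball. The order $\sqrt n$ is optimal for balls, see Remark \ref{r:veronese}. We stress that all distances in this paper are those of the ambient space. Our results do not settle the corresponding problem for the intrinsic metric of a Riemannian manifold, and we do not know if \eqref{e:main} holds with $1$ in place of $\gamma_n$.

It is instructive to compare Theorem \ref{t:main} with the sharp bounds of Bombieri and Simon \cite{BS} and Almgren \cite{Al} for the filling radius and the filling volume of a cycle in $\R^N$. Those theorems hold in every codimension, but they produce a chain bounded by the cycle, and they do not say how far an individual point has to travel. The methods of \cite{Pa,Na,AN} do give this control, by cutting the set repeatedly along separating hypersurfaces.

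We make no cuts. Instead, we move the set with speed at most one, so that its volume decreases as fast as possible. The required velocity field is supplied by Main Lemma \ref{l:main1}, which is a dual form of the Sobolev inequality of Allard \cite{All} and Michael and Simon \cite{MS}. For our purpose the constant must have the optimal order in $n$ and must not depend on $N$. The constant in Brendle's inequality \cite{Br} is sharp in codimensions one and two, but it degenerates as the codimension grows.

To construct the field we start from an argument of Castillon \cite{Ca}, who projected a submanifold onto an $n$-plane, transported the image measure optimally onto a ball, and averaged the resulting inequalities over all planes. We use Gaussian linear maps, and we average the transport potentials themselves. In this average the gradients cancel to a large extent, whereas the Hessians, being non-negative, do not. This removes the dependence on $N$. It also makes the field the gradient of a convex function, so the deformation takes place in the class of $1$-Lipschitz maps, and a compactness argument replaces the analysis of a flow. Theorem \ref{t:local} follows from a localized version of the construction, Main Lemma \ref{l:main2}.

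\section{Preliminaries}

\subsection{Notation}
The integers $1\le n\le N$ are fixed, and all the numerical constants below are independent of them. Balls $B(x,r)$ are open. For a map $\vphi:\R^N\to\R^N$ we set $\|\vphi-\id\|=\sup_{x\in\R^N}|\vphi(x)-x|$, and $\Lip\vphi$ is its Lipschitz constant.

If $Z$ is a $C^1$ vector field and $T\subset\R^N$ is a subspace with orthonormal basis $\{e_i\}$, we write
$$\dv_TZ(x)=\sum_i\langle DZ(x)e_i,e_i\rangle.$$
Notice that $\dv_T\nabla\Psi\ge0$ whenever $\Psi$ is smooth and convex.

\subsection{Rectifiable sets and Jacobians}
By a rectifiable set we mean a Borel set $X\subset\R^N$ with $\HH^n(X)<\infty$ which is covered, up to an $\HH^n$-null set, by countably many Lipschitz images of $\R^n$. We refer to \cite[Chapter 2]{AFP} for the following facts. At $\HH^n$-a.e.\ $x\in X$ the set $X$ has density one and an approximate tangent plane $T_xX$. We abbreviate $\dv_XZ(x)=\dv_{T_xX}Z(x)$.

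A Lipschitz map $\vphi$ defined on $\R^N$ is differentiable along $T_xX$ at a.e.\ $x\in X$, and we denote by $J_X\vphi$ the $n$-dimensional Jacobian of this differential. For Borel functions $h\ge0$, the area formula states that
\begin{equation}\label{e:area}
\int_Xh\,J_X\vphi\,d\HH^n=\int\sum_{x\in X\cap\vphi^{-1}(y)}h(x)\,d\HH^n(y).
\end{equation}
In particular $\HH^n(\vphi(A))\le\int_AJ_X\vphi\,d\HH^n$ for every Borel set $A\subset X$.

\begin{lemma}\label{l:variation}
Let $X$ be compact and rectifiable, let $\vphi:\R^N\to\R^N$ be Lipschitz, and put $E=\vphi(X)$. For a Borel set $A\subset X$ let $f_A(y)=\#(A\cap\vphi^{-1}(y))$. Let $Z$ be a $C^1$ vector field with bounded derivative, and set $\vphi_\tau=(\id-\tau Z)\circ\vphi$. Then, as $\tau\to0$,
$$\int_AJ_X\vphi_\tau\,d\HH^n=\int_Ef_A\,d\HH^n-\tau\int_Ef_A\,\dv_EZ\,d\HH^n+O(\tau^2).$$
\end{lemma}

\begin{proof}
The Jacobian of $I-\tau DZ(y)$ on an $n$-plane $T$ is $1-\tau\dv_TZ(y)+O(\tau^2)$, uniformly in $y$ and $T$. At a.e.\ point $x$ where $J_X\vphi(x)>0$, the differential of $\vphi$ maps $T_xX$ onto $T_{\vphi(x)}E$. Where $J_X\vphi$ vanishes, so does $J_X\vphi_\tau$. Now apply the chain rule and \eqref{e:area}.
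\end{proof}

\begin{lemma}\label{l:compact}
Let $X$ be rectifiable, and let $\vphi_k:\R^N\to\R^N$ be maps for which $\|\vphi_k-\id\|$ and $\Lip\vphi_k$ are bounded. Then a subsequence converges locally uniformly to a map $\vphi$. Along this subsequence,
$$\|\vphi-\id\|\le\liminf_k\|\vphi_k-\id\|,\qquad\Lip\vphi\le\liminf_k\Lip\vphi_k,$$
and, for every Borel set $A\subset X$,
$$\int_AJ_X\vphi\,d\HH^n\le\liminf_k\int_AJ_X\vphi_k\,d\HH^n.$$
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, only the last inequality needs an explanation. Up to a null set, $A$ is a countable disjoint union of sets $g(D)$, where $g:\R^n\to\R^N$ is Lipschitz and is injective on the bounded Borel set $D$. On each of these,
$$\int_{g(D)}J_X\vphi_k\,d\HH^n=\int_D\big|\partial_1(\vphi_k\circ g)\wedge\dots\wedge\partial_n(\vphi_k\circ g)\big|\,dy.$$
The minors of a locally uniformly convergent sequence of equi-Lipschitz maps converge weakly $*$ in $L^\infty$ (see \cite[Theorem 2.16]{AFP}). So the inequality holds on each piece, and we sum over the pieces using Fatou's lemma.
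\end{proof}

\subsection{Purely unrectifiable sets}
Every Borel set of finite $\HH^n$ measure is the union of a rectifiable set and a purely $n$-unrectifiable set. To discard the second one we use a theorem of Bate \cite{Ba}. (Its version for general metric spaces has a lower density hypothesis, which is not required in Euclidean space; see also \cite{BW}.)

\begin{theorem}[Bate]\label{t:bate}
Let $S\subset\R^N$ be a purely $n$-unrectifiable Borel set with $\HH^n(S)<\infty$. In the space of bounded $1$-Lipschitz maps $g:\R^N\to\R^N$ with the supremum distance, those satisfying $\HH^n(g(S))=0$ are dense.
\end{theorem}

Approximating the nearest point projection onto a large ball, we obtain the next statement. It is our only use of Theorem \ref{t:bate}, and a reader interested in submanifolds or polyhedra may skip it.

\begin{lemma}\label{l:reduce}
If $X$ is compact, $\HH^n(X)<\infty$ and $\delta>0$, then there is a $1$-Lipschitz map $g:X\to\R^N$ such that $g(X)$ is rectifiable and $|g(x)-x|\le\delta$ on $X$.
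\end{lemma}

\subsection{Widths}
For every continuous map $\vphi:X\to\R^N$ it is clear that
\begin{equation}\label{e:triangle}
W_{n-1}(X)\le\sup_{x\in X}|\vphi(x)-x|+W_{n-1}(\vphi(X)).
\end{equation}
We will also need the simplest case of the Federer--Fleming argument.

\begin{lemma}\label{l:null}
If $Y\subset\R^N$ is compact and $\HH^n(Y)=0$, then $W_{n-1}(Y)=0$.
\end{lemma}

\begin{proof}
Fix $h>0$. The projections of $Y$ onto the coordinate $n$-planes are null sets. Hence we can choose $a\in\R^N$ so that no $y\in Y$ satisfies $y_i\in a_i+h\Z$ for $n$ different indices $i$. By compactness, there is $\sigma\in(0,h/2)$ such that, for each $y\in Y$, at most $n-1$ of the coordinates $y_i$ are within distance $\sigma$ of $a_i+h\Z$.

Let $F_i:\R\to\R$ be the continuous function which sends each interval $[a_i+kh+\sigma,\,a_i+(k+1)h-\sigma]$, $k\in\Z$, to its midpoint and is affine between these intervals. The map $F(y)=(F_1(y_1),\dots,F_N(y_N))$ takes $Y$ into a bounded part of the $(n-1)$-skeleton of a cubical grid, and $|F(y)-y|\le h\sqrt N$. Now let $h\to0$.
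\end{proof}

Let us also justify the assertion made above about a closed disc $D$ of radius $r$, centered at $0$ in an $n$-plane. The constant map shows that $W_{n-1}(D)\le r$. Suppose that $\sup_D|F(x)-x|=t<r$, and let $\Pi$ be the orthogonal projection onto the plane. For $y\in D$ with $|y|\le r-t$, the map $x\mapsto y+x-\Pi F(x)$ sends $D$ into itself, so it has a fixed point. Thus $\Pi F(D)$ contains an $n$-dimensional disc, and $F(D)$ does not lie in a polyhedron of dimension $n-1$.

\subsection{Convex functions and optimal transport}
The distributional Hessian of a convex function $u:\R^n\to\R$ is a measure with values in the non-negative matrices. We denote by $D^2u$ the density of its absolutely continuous part, which agrees a.e.\ with the Hessian in the sense of Alexandrov. If $u_\delta$ are the standard mollifications of $u$, then $D^2u_\delta\to D^2u$ a.e., by the Lebesgue differentiation theorem for measures.

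The following is a special case of the theorems of Brenier \cite{Bre} and McCann \cite[Theorem 4.4]{Mc}.

\begin{theorem}\label{t:brenier}
Let $p$ be a compactly supported probability density on $\R^n$. There is a convex $1$-Lipschitz function $u:\R^n\to\R$ such that $\nabla u$ pushes $p\,dy$ forward to the uniform probability measure on the unit ball, and
$$\det D^2u(y)=\omega_n\,p(y)\quad\text{ for $p\,dy$-almost every }y.$$
\end{theorem}

To make Brenier's potential finite and $1$-Lipschitz on all of $\R^n$, one replaces it by the supremum of its affine minorants with slopes in the closed unit ball. This does not change its gradient $p\,dy$-almost everywhere.

\section{Gaussian determinants}\label{s:gauss}

In this section we estimate the constant defined in \eqref{e:gamma}.

\begin{lemma}\label{l:gamma}
We have $\gamma_n<2$ and $\gamma_n\omega_n^{-1/n}<\sqrt n$ for every $n\ge1$. Moreover, $\limsup_{n\to\infty}\gamma_n\le\sqrt e$.
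\end{lemma}

\begin{proof}
By Gram--Schmidt orthogonalization, $(\det G_n)^2$ is distributed as a product $\xi_1\cdots\xi_n$, where $\xi_k$ is a chi-squared variable with $k$ degrees of freedom. Recall that $\E\log\xi_k=\log2+\psi(k/2)$, where $\psi=\Gamma'/\Gamma$. The classical inequality $\psi(t)>\log(t-\frac12)$, valid for $t>\frac12$, gives $\E\log\xi_k>\log(k-1)$ for $k\ge2$. Also $\E\log\xi_1=-1.27\ldots>-\log4$. By Jensen's inequality,
$$\big(\E|\det G_n|^{1/n}\big)^{2n}\ge\exp\Big(\sum_{k=1}^n\E\log\xi_k\Big)>\frac{(n-1)!}4.$$
Therefore $\gamma_n^{2n}<4b_n$, where $b_n=n^n/(n-1)!$. We have $b_1=1$, and the ratios $b_{n+1}/b_n=(1+1/n)^{n+1}$ decrease from $4$ to $e$. Hence $4b_n\le4^n$ and $b_n^{1/n}\to e$, which gives the two bounds for $\gamma_n$. Finally, the unit ball of $\R^n$ contains a cube of side $2/\sqrt n$, so that $\omega_n^{-1/n}\le\sqrt n/2$.
\end{proof}

\section{The two main lemmas and the proofs of the theorems}

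We can now state the two results on which the theorems rest. Their proofs occupy the two parts into which the rest of the paper is divided.

\subsection*{Part I}
On a flat disc of radius $r$ centered at the origin, the field $x/r$ has length at most $1$ and divergence $n/r$. The first lemma says that every rectifiable set of the same volume admits a field which is, on average, almost as good.

\begin{mlemma}\label{l:main1}
Let $E\subset\R^N$ be compact and rectifiable. Let $f\ge0$ be an $\HH^n$-integrable function on $E$, and let $r>0$ satisfy
$$\HH^n(\{f>0\})\le\omega_nr^n.$$
For every $\lambda<n/(\gamma_nr)$ there is a smooth convex function $\Psi:\R^N\to\R$, with bounded Hessian and $|\nabla\Psi|\le1$, such that
\begin{equation}\label{e:ml1}
\int_Ef\,\dv_E\nabla\Psi\,d\HH^n\ge\lambda\int_Ef\,d\HH^n.
\end{equation}
\end{mlemma}

\subsection*{Part II}
When only the volumes of balls are controlled, we have to allow some stretching. For $L>0$, denote by $\ZZ(L)$ the set of smooth compactly supported vector fields $Z$ on $\R^N$ such that
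$$|Z(x)|\le1\quad\text{ and }\quad\langle DZ(x)e,e\rangle\ge-L|e|^2\quad\text{ for all }x,e\in\R^N.$$
Observe that $\ZZ(L)$ is convex.

\begin{mlemma}\label{l:main2}
Let $E\subset\R^N$ be compact and rectifiable, and let $\rho,s>0$ satisfy
$$\HH^n(E\cap B(x,\rho))\le\omega_ns^n\quad\text{ for all }x\in\R^N.$$
Put $L=400n/\rho$. For every $\HH^n$-integrable function $f\ge0$ on $E$ there is $Z\in\ZZ(L)$ such that
$$\int_Ef\,\dv_EZ\,d\HH^n\ge\Big(\frac n{10s}-L\Big)\int_Ef\,d\HH^n.$$
\end{mlemma}

\subsection{The proof of Theorem \ref{t:main}}

\begin{proof}[\bf Proof of Theorem \ref{t:main} using Main Lemma \ref{l:main1}]
Assume first that $X$ is rectifiable, and fix $\gamma>\gamma_n$. For a $1$-Lipschitz map $\vphi:\R^N\to\R^N$, set
$$r(\vphi)=\Big(\frac1{\omega_n}\int_XJ_X\vphi\,d\HH^n\Big)^{1/n},\qquad\mathcal F(\vphi)=\|\vphi-\id\|+\gamma\,r(\vphi).$$
By Lemma \ref{l:compact}, $\mathcal F$ attains its minimum over the $1$-Lipschitz maps at some $\vphi$. We claim that $r:=r(\vphi)$ is zero.

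Suppose that $r>0$. Let $E=\vphi(X)$ and $f(y)=\#(X\cap\vphi^{-1}(y))$. By \eqref{e:area},
$$\HH^n(E)\le\int_Ef\,d\HH^n=\omega_nr^n.$$
Choose $\lambda$ with $n/(\gamma r)<\lambda<n/(\gamma_nr)$, and let $\Psi$ be given by Main Lemma \ref{l:main1}. For small $\tau>0$ we have $0\le I-\tau D^2\Psi\le I$ everywhere. Hence $\vphi_\tau=(\id-\tau\nabla\Psi)\circ\vphi$ is $1$-Lipschitz, and $\|\vphi_\tau-\id\|\le\|\vphi-\id\|+\tau$. Lemma \ref{l:variation} and \eqref{e:ml1} give $r(\vphi_\tau)^n\le r^n(1-\lambda\tau)+O(\tau^2)$. Consequently,
$$\mathcal F(\vphi_\tau)\le\mathcal F(\vphi)+\tau\Big(1-\frac{\gamma\lambda r}n\Big)+O(\tau^2).$$
Since $\gamma\lambda r>n$, this contradicts the minimality of $\vphi$, and the claim follows.

We have found a $1$-Lipschitz map with $r(\vphi)=0$ and
$$\|\vphi-\id\|=\mathcal F(\vphi)\le\mathcal F(\id)=\gamma\,\big(\HH^n(X)/\omega_n\big)^{1/n}.$$
Letting $\gamma$ decrease to $\gamma_n$ and using Lemma \ref{l:compact} once more, we obtain such a map with $\gamma_n$ in place of $\gamma$. By \eqref{e:area} it satisfies $\HH^n(\vphi(X))=0$. This is the last assertion of the theorem. Together with \eqref{e:triangle} and Lemmas \ref{l:null} and \ref{l:gamma}, it yields \eqref{e:main}.

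For a general compact set $X$, take $g$ as in Lemma \ref{l:reduce}. Then $\HH^n(g(X))\le\HH^n(X)$ and $W_{n-1}(X)\le\delta+W_{n-1}(g(X))$. We apply \eqref{e:main} to $g(X)$ and let $\delta\to0$.
\end{proof}

\subsection{The proof of Theorem \ref{t:local}}
Here it is not enough to decrease the total volume. We divide $X$ into small pieces and decrease the volumes of all of them at the same rate.

\begin{proof}[\bf Proof of Theorem \ref{t:local} using Main Lemma \ref{l:main2}]
Put
$$\rho=10^4r,\qquad L=\frac{400n}\rho=\frac n{25r},\qquad t_*=20r.$$
By compactness $\HH^n(X)<\infty$. If $g$ is as in Lemma \ref{l:reduce} with $\delta\le\rho$, then $g(X)\cap B(x,3\rho)\subset g(X\cap B(x,4\rho))$. So, as in the previous proof, we may assume that $X$ is rectifiable and that
\begin{equation}\label{e:hyp}
\HH^n(X\cap B(x,3\rho))\le\omega_nr^n\quad\text{ for all }x\in\R^N.
\end{equation}

Fix a finite partition $\mathcal Q$ of $X$ into Borel sets of diameter at most $\rho$. For $t\in[0,t_*]$, say that $\vphi:\R^N\to\R^N$ is \emph{$t$-admissible} if $\|\vphi-\id\|\le t$, $\Lip\vphi\le e^{2Lt}$, and
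\begin{equation}\label{e:adm}
\int_QJ_X\vphi\,d\HH^n\le\Big(1-\frac t{t_*}\Big)^n\HH^n(Q)\quad\text{ for all }Q\in\mathcal Q.
\end{equation}
The identity is $0$-admissible. By Lemma \ref{l:compact} there is a largest $t\in[0,t_*]$ for which a $t$-admissible map $\vphi$ exists. If $t=t_*$, then $\HH^n(\vphi(X))=0$, and the theorem follows from \eqref{e:triangle} and Lemma \ref{l:null}.

Suppose then that $t<t_*$. Write $E=\vphi(X)$ and $s=r(1-t/t_*)$, so that $t_*-t=20s$. If $\vphi(Q)$ meets $B(x,\rho)$, then $Q\subset B(x,3\rho)$, because $t\le\rho$. Summing \eqref{e:adm} over these $Q$ and using \eqref{e:hyp}, we get
\begin{equation}\label{e:localmass}
\HH^n(E\cap B(x,\rho))\le\omega_ns^n\quad\text{ for all }x\in\R^N.
\end{equation}
Let $f_Q$ be as in Lemma \ref{l:variation}, let $a_Q=\int_Ef_Q\,d\HH^n=\int_QJ_X\vphi\,d\HH^n$, and let $\mathcal Q'$ be the family of those $Q$ with $a_Q>0$. This family is not empty, since otherwise $\vphi$ would be $t_*$-admissible. For $Q\in\mathcal Q'$ and $Z\in\ZZ(L)$, put
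$$y_Q(Z)=\frac1{a_Q}\int_Ef_Q\,\dv_EZ\,d\HH^n.$$

\begin{claim}\label{cl:minimax}
There is $Z\in\ZZ(L)$ such that $y_Q(Z)>n/(20s)$ for all $Q\in\mathcal Q'$.
\end{claim}

Indeed, otherwise the convex set $\{(y_Q(Z))_{Q\in\mathcal Q'}:Z\in\ZZ(L)\}$ is disjoint from the open orthant where all coordinates exceed $n/(20s)$. Separating the two sets by a hyperplane, we find numbers $p_Q\ge0$ with sum $1$ such that
$$\sum_{Q\in\mathcal Q'}p_Q\,y_Q(Z)\le\frac n{20s}\quad\text{ for all }Z\in\ZZ(L).$$
The function $f=\sum_Qp_Qf_Q/a_Q$ has integral $1$. By \eqref{e:localmass}, Main Lemma \ref{l:main2} provides $Z\in\ZZ(L)$ for which the left hand side is at least
$$\frac n{10s}-\frac n{25r}\ge\frac n{10s}-\frac n{25s}>\frac n{20s}.$$
This contradiction proves the claim.

Take $Z$ as in Claim \ref{cl:minimax}, and let $\vphi_\tau=(\id-\tau Z)\circ\vphi$ with $\tau>0$ small. Clearly $\|\vphi_\tau-\id\|\le t+\tau$. For unit vectors $e$ we have, uniformly in $x$ and $e$,
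$$|e-\tau DZ(x)e|^2\le1+2L\tau+O(\tau^2)\le e^{4L\tau},$$
so $\Lip\vphi_\tau\le e^{2L(t+\tau)}$. For $Q\in\mathcal Q'$, Lemma \ref{l:variation}, the strict inequality in the claim, and Bernoulli's inequality give
$$\int_QJ_X\vphi_\tau\,d\HH^n\le a_Q\Big(1-\frac{n\tau}{t_*-t}\Big)\le a_Q\Big(1-\frac\tau{t_*-t}\Big)^n\le\Big(1-\frac{t+\tau}{t_*}\Big)^n\HH^n(Q).$$
For the other sets $Q$ the left hand side is zero. Thus $\vphi_\tau$ is $(t+\tau)$-admissible, which contradicts the choice of $t$.
\end{proof}

\subsection{The proof of Corollary \ref{c:sys}}
The passage from widths to loops is due to Gromov \cite[Appendix 1]{Gr1}. We recall the argument in the form that we need.

\begin{lemma}\label{l:loop}
If $M\subset\R^N$ is an essential $n$-dimensional submanifold and $R>W_{n-1}(M)$, then some ball of radius $R$ contains a loop of $M$ which is not contractible in $M$.
\end{lemma}

\begin{proof}
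Let $F$ map $M$ into a polyhedron of dimension at most $n-1$, with $\sup|F(x)-x|<R$. Pull back a sufficiently fine open cover of the polyhedron of multiplicity at most $n$, and pass to connected components. We obtain a finite cover of $M$, of multiplicity at most $n$, by connected open sets $U_i$, each contained in a ball of radius $R$.

Suppose that all loops in each $U_i$ are contractible in $M$. Then the preimage of $U_i$ in the universal cover $\widetilde M$ is a disjoint union of copies of $U_i$, which are permuted freely by $\pi=\pi_1(M)$. The nerve of the cover of $\widetilde M$ by all these copies has dimension at most $n-1$. Distinct vertices of a simplex lie in distinct orbits, so $\pi$ acts freely on the nerve. A partition of unity lifted from $M$ maps $\widetilde M$ equivariantly to the nerve, and the nerve maps equivariantly to the $(n-1)$-skeleton of the universal cover of $K(\pi,1)$. Passing to quotients, we see that $M$ is not essential.
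\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c:sys}]
By Theorem \ref{t:main} and Lemma \ref{l:gamma} we have $W_{n-1}(M)<\sqrt n\,\HH^n(M)^{1/n}$, and Lemma \ref{l:loop} gives (1). If the conclusion of (2) fails, then Theorem \ref{t:local} applies with $r=10^{-5}R$. It shows that $W_{n-1}(M)<R$, and Lemma \ref{l:loop} contradicts the hypothesis of (2).
\end{proof}

\begin{rem}\label{r:veronese}
The map $x\mapsto x\otimes x/\sqrt2$ on the unit sphere $S^n$ induces an isometric embedding of the round projective space. A non-contractible loop lifts to a path joining two antipodal points, so it contains the images of two orthogonal vectors, and these are at distance $1$. Since the $n$-th root of the volume is comparable to $n^{-1/2}$, the order $\sqrt n$ in Corollary \ref{c:sys} cannot be improved.
\end{rem}

\part*{Part I: Contracting fields via Gaussian averages}

\section{The case of a single linear map}

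Throughout Part I, $E\subset\R^N$ is a compact rectifiable set. For a linear map $P:\R^N\to\R^n$, the Jacobian $J_EP(x)$ is the absolute value of the determinant of the restriction of $P$ to $T_xE$. The next lemma adapts the argument of Castillon \cite{Ca} to rectifiable sets and to maps which need not be orthogonal projections.

\begin{lemma}\label{l:single}
Let $f\ge0$ be a bounded Borel function on $E$ with $\int_Ef\,d\HH^n=1$. Let $P:\R^N\to\R^n$ be linear and let $\ve>0$. There is a smooth convex function $v:\R^n\to\R$, with bounded Hessian and $|\nabla v|\le1$, such that
$$\int_Ef\,\dv_E\nabla(v\circ P)\,d\HH^n\ge n\,\omega_n^{1/n}\int_Ef^{1+1/n}\,(J_EP)^{1/n}\,d\HH^n-\ve.$$
\end{lemma}

\begin{proof}
Let $E'=\{x\in E:f(x)>0,\ J_EP(x)>0\}$ and $m=\int_{E'}f\,d\HH^n\le1$. If $m=0$ we take $v=0$, so assume that $m>0$. By \eqref{e:area}, the image of the measure $f\,\HH^n|_{E'}$ under $P$ has the density
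$$q(y)=\sum_{x\in E'\cap P^{-1}(y)}\frac{f(x)}{J_EP(x)}.$$
Apply Theorem \ref{t:brenier} to $p=q/m$, and let $u_\delta$ be the mollifications of the resulting function $u$. They are smooth, convex and $1$-Lipschitz, and each has a bounded Hessian.

A property which holds $q\,dy$-almost everywhere holds at $Px$ for $\HH^n$-a.e.\ $x\in E'$. Therefore, for a.e.\ $x\in E'$, we have $D^2u_\delta(Px)\to D^2u(Px)$ and
$$\det D^2u(Px)=\frac{\omega_n\,q(Px)}m\ge\frac{\omega_nf(x)}{J_EP(x)}.$$
Fix such a point, and let $S$ be the matrix of $P|_{T_xE}$ in an orthonormal basis of $T_xE$. The matrix $S^{t}D^2u(Px)S$ is symmetric and non-negative, so the inequality between the arithmetic and geometric means yields
\begin{align*}
\lim_{\delta\to0}\dv_E\nabla(u_\delta\circ P)(x)&=\tr\big(S^{t}D^2u(Px)S\big)\\
&\ge n\big(J_EP(x)^2\det D^2u(Px)\big)^{1/n}\ge n\big(\omega_nf(x)\,J_EP(x)\big)^{1/n}.
\end{align*}
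Since $u_\delta\circ P$ is convex, $\dv_E\nabla(u_\delta\circ P)\ge0$ a.e.\ on $E$. We multiply by $f$ and use Fatou's lemma. It follows that $v=u_\delta$ has the required property for $\delta$ small enough.
\end{proof}

\section{Averaging over Gaussian maps}

A Gaussian map $P:\R^N\to\R^n$ has operator norm of order $\sqrt N$, so the gradient of a single function $v\circ P$ may be far too large. However, the derivative of $v\circ P$ in a fixed direction $e$ is at most $|Pe|$, which is typically of order $\sqrt n$. This is the bound that is inherited by the average.

\begin{proof}[\bf Proof of Main Lemma \ref{l:main1}]
We may assume that $f$ is a Borel function with positive integral. We may also assume that it is bounded. Indeed, since $\dv_E\nabla\Psi\ge0$, the general case follows by applying the bounded one to $\min(f,k)$, with $k$ large and a slightly larger value of $\lambda$. Finally, we normalize so that $\int_Ef\,d\HH^n=1$.

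Put $I=\int_Ef^{1+1/n}\,d\HH^n$. By H\"older's inequality on the set $\{f>0\}$, we have $1\le I^{n/(n+1)}(\omega_nr^n)^{1/(n+1)}$. That is,
\begin{equation}\label{e:holder}
\omega_n^{1/n}\,I\ge\frac1r.
\end{equation}

Let $P$ be an $n\times N$ matrix with independent standard Gaussian entries. Then $\E\,P^{t}P$ is $n$ times the identity of $\R^N$. By rotation invariance, the restriction of $P$ to any fixed $n$-plane is distributed as $G_n$. So Fubini's theorem and \eqref{e:gamma} give
$$\E\int_Ef^{1+1/n}(J_EP)^{1/n}\,d\HH^n=\frac{\sqrt n}{\gamma_n}\,I.$$
Fix $\ve\in(0,1)$. By the law of large numbers, applied to independent copies of $P$, there are linear maps $P_1,\dots,P_k$ such that
\begin{equation}\label{e:lln1}
\frac1k\sum_{i=1}^k|P_ie|^2\le(1+\ve)^2\,n\quad\text{ for all unit vectors }e\in\R^N,
\end{equation}
and
\begin{equation}\label{e:lln2}
\frac1k\sum_{i=1}^k\int_Ef^{1+1/n}(J_EP_i)^{1/n}\,d\HH^n\ge(1-\ve)\frac{\sqrt n}{\gamma_n}\,I.
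\end{equation}

For each $i$, let $v_i$ be the function given by Lemma \ref{l:single} for the map $P_i$, and define
$$\Psi=\frac1{(1+\ve)\sqrt n}\cdot\frac1k\sum_{i=1}^kv_i\circ P_i.$$
This function is smooth and convex, and its Hessian is bounded. For a unit vector $e$ we have $|\partial_e(v_i\circ P_i)|\le|P_ie|$. Thus \eqref{e:lln1} and the Cauchy--Schwarz inequality show that $|\partial_e\Psi|\le1$ everywhere, and so $|\nabla\Psi|\le1$. On the other hand, Lemma \ref{l:single}, \eqref{e:lln2} and \eqref{e:holder} give
$$\int_Ef\,\dv_E\nabla\Psi\,d\HH^n\ge\frac{1-\ve}{1+\ve}\cdot\frac{n\,\omega_n^{1/n}I}{\gamma_n}-\ve\ge\frac{1-\ve}{1+\ve}\cdot\frac n{\gamma_nr}-\ve.$$
The last expression exceeds $\lambda$ if $\ve$ is small enough.
\end{proof}

\part*{Part II: From total volume to volumes of balls}

\section{Cut-off functions adapted to the set}

In this part $E$, $\rho$ and $s$ are as in Main Lemma \ref{l:main2}, and $\mu=\HH^n|_E$. We want to patch together fields given by Main Lemma \ref{l:main1}. The gradients in a standard partition of unity of $\R^N$ have bounds depending on $N$, so we build the cut-off functions from $\mu$ instead. Each point will be treated at a scale where the growth of $\mu$ around it is at most exponential in $n$.

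For $j\ge0$, set
$$\rho_j=10^{-j}\rho,\qquad s_j=20^{-j}s,$$
and
$$E_j=\big\{x\in E:\ \mu(B(x,\rho_j))\le\omega_ns_j^n\ \text{ and }\ \mu(B(x,\rho_{j+1}))>\omega_ns_{j+1}^n\big\}.$$

\begin{lemma}\label{l:cover}
The sets $E_j$, $j\ge0$, cover $\mu$-almost all of $E$.
\end{lemma}

\begin{proof}
The inequality $\mu(B(x,\rho_j))\le\omega_ns_j^n$ holds for $j=0$ by hypothesis. If $x\in E$ belongs to none of the sets $E_j$, then it holds for all $j$, by induction. As $s_j/\rho_j\to0$, the point $x$ is then not a point of density one of $E$.
\end{proof}

In the next lemma we raise bump functions to the $n$-th power, so that an overlap which is exponential in $n$ costs only a factor $n$ in the gradient. This device comes from the theory of Lipschitz extensions, see Johnson, Lindenstrauss and Schechtman \cite{JLS}.

\begin{lemma}\label{l:cutoff}
For each $j\ge0$ there is a finite family $\{\chi_{j,a}\}_{a\in A_j}$ of non-negative functions in $C_c^\infty(\R^N)$ with the following properties:
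\begin{enumerate}
\item $\sum_a\chi_{j,a}\le1$ on $\R^N$, and $\sum_a\chi_{j,a}\ge\frac12$ on $E_j$;
\item $\mu(\{\chi_{j,a}>0\})\le\omega_ns_j^n$ for every $a\in A_j$;
\item $\sum_a|\nabla\chi_{j,a}|\le40n/\rho_{j+1}$ on $\R^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell=\rho_{j+1}$, so that $\rho_j=10\ell$. Let $A_j$ be a maximal subset of $E_j$ whose points are at mutual distances at least $2\ell$. The balls $B(a,\ell)$, $a\in A_j$, are disjoint and have measure greater than $\omega_ns_{j+1}^n$, so $A_j$ is finite. The balls $B(a,2\ell)$ cover $E_j$.

Suppose that a point of $\R^N$ belongs to $B(a_i,4\ell)$ for distinct $a_1,\dots,a_k\in A_j$. Then all the balls $B(a_i,\ell)$ lie in $B(a_1,\rho_j)$, whose measure is at most $\omega_ns_j^n$. Hence
\begin{equation}\label{e:overlap}
k\le(s_j/s_{j+1})^n=20^n.
\end{equation}

Choose smooth functions $h_a:\R^N\to[0,1]$, equal to $1$ on $B(a,2\ell)$ and compactly supported in $B(a,4\ell)$, with $|\nabla h_a|\le1/\ell$. Define
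$$H=\sum_{a\in A_j}h_a^n,\qquad\chi_{j,a}=\frac{h_a^n}{1+H}.$$
Since $H\ge1$ on $E_j$, property (1) holds. Property (2) holds because $B(a,4\ell)\subset B(a,\rho_j)$ and $a\in E_j$. By \eqref{e:overlap} and H\"older's inequality, at every point $x$ we have
$$\sum_a|\nabla(h_a^n)|\le\frac n\ell\sum_{a:\,x\in B(a,4\ell)}h_a^{n-1}\le\frac{20n}\ell\,H^{1-1/n}\le\frac{20n}\ell\,(1+H),$$
where zeroth powers are read as $1$ if $n=1$. Therefore
$$\sum_a|\nabla\chi_{j,a}|\le\frac{\sum_a|\nabla(h_a^n)|}{1+H}+\frac{H\,|\nabla H|}{(1+H)^2}\le\frac{40n}\ell,$$
which is (3).
\end{proof}

\section{Construction of the localized field}

\begin{proof}[\bf Proof of Main Lemma \ref{l:main2}]
By Lemma \ref{l:cover} we can choose $j_0$ so that the set $F=E_0\cup\dots\cup E_{j_0}$ satisfies
\begin{equation}\label{e:most}
\int_Ff\,d\mu\ge\frac45\int f\,d\mu.
\end{equation}
For $j\le j_0$ and $a\in A_j$, apply Main Lemma \ref{l:main1} to the function $f\chi_{j,a}$. By Lemma \ref{l:cutoff}(2) we may take $r=s_j$, and since $\gamma_n<2$ we may take $\lambda=n/(2s_j)$. We obtain smooth convex functions $\Psi_{j,a}$ with $|\nabla\Psi_{j,a}|\le1$ and
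\begin{equation}\label{e:piece}
\int f\chi_{j,a}\,\dv_E\nabla\Psi_{j,a}\,d\mu\ge\frac{20^jn}{2s}\int f\chi_{j,a}\,d\mu.
\end{equation}
Define
$$Z=\frac12\sum_{j=0}^{j_0}20^{-j}\sum_{a\in A_j}\chi_{j,a}\,\nabla\Psi_{j,a}.$$
This field is smooth and compactly supported, and $|Z|\le\frac12\sum_j20^{-j}\le1$.

Let $T\subset\R^N$ be a subspace of any dimension. For each $j$ and $a$,
$$\dv_T(\chi_{j,a}\nabla\Psi_{j,a})\ge\chi_{j,a}\,\dv_T\nabla\Psi_{j,a}-|\nabla\chi_{j,a}|.$$
By Lemma \ref{l:cutoff}(3), the terms with $\nabla\chi_{j,a}$ contribute at most
$$\frac12\sum_{j\ge0}20^{-j}\,\frac{40n\cdot10^{j+1}}\rho=\frac{400n}\rho=L.$$
Thus
\begin{equation}\label{e:divZ}
\dv_TZ\ge\frac12\sum_{j=0}^{j_0}20^{-j}\sum_{a\in A_j}\chi_{j,a}\,\dv_T\nabla\Psi_{j,a}-L.
\end{equation}
Taking $T$ to be a line and using the convexity of the functions $\Psi_{j,a}$, we see that $Z\in\ZZ(L)$.

Finally, take $T=T_xE$ in \eqref{e:divZ} and integrate against $f\,d\mu$. From \eqref{e:piece}, Lemma \ref{l:cutoff}(1) and \eqref{e:most} we conclude that
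\begin{align*}
\int f\,\dv_EZ\,d\mu&\ge\frac n{4s}\sum_{j=0}^{j_0}\sum_{a\in A_j}\int f\chi_{j,a}\,d\mu-L\int f\,d\mu\\
&\ge\frac n{8s}\int_Ff\,d\mu-L\int f\,d\mu\ \ge\ \Big(\frac n{10s}-L\Big)\int f\,d\mu.\qedhere
\end{align*}
\end{proof}

\end{document}
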